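\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Hyp{\mathbb H}
\newcommand\cv{\mathcal X}
\newcommand\PS{\mathcal{PS}}
\newcommand\CC{\mathcal C}
\newcommand\Out{\operatorname{Out}}
\newcommand\tr{\operatorname{tr}}
\newcommand\inte{\operatorname{int}}
\newcommand\PSLtC{\operatorname{PSL}_2(\C)}
\newcommand\SLtC{\operatorname{SL}_2(\C)}
\newcommand\til{\widetilde}

\title[The largest domain of discontinuity of $\Out(F_n)$]
{On the largest domain of discontinuity of $\Out(F_n)$ on $\PSLtC$ characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

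\begin{abstract}
We prove that the action of $\Out(F_n)$ on the $\PSLtC$ character variety has a largest domain of discontinuity, and that the primitive-stable characters form a union of its connected components. In rank two they form the whole domain, as Minsky conjectured, and the action on their complement is conservative. The main step is a characterization of primitive stability by translation lengths, valid in every rank.
\end{abstract}

\maketitle

\section{Introduction}

For $n\ge2$, the group $\Out(F_n)$ acts by precomposition on the variety $\cv(F_n)$ of $\PSLtC$ characters of the free group $F_n$. A \emph{domain of discontinuity} is an open invariant subset on which the action is properly discontinuous. The Schottky characters form one, and Minsky \cite{Min} found a strictly larger one, the set $\PS(F_n)$ of \emph{primitive-stable} characters.

Minsky also showed that every domain of discontinuity lies in the set $\PS'(F_n)$ of characters that are Schottky on all proper free factors. He conjectured that $\PS(F_n)$ is the largest domain of discontinuity \cite[Conjecture 5.3]{Min}, while pointing out that a largest one was not known to exist. See \cite{CMS} for a recent survey. We prove the following.

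\begin{theorem}\label{main}
Let $n\ge 2$.
\begin{enumerate}
\item The union $\Omega(F_n)$ of all domains of discontinuity is itself a domain of discontinuity.
\item $\PS(F_n)$ is a union of connected components of the interior of $\PS'(F_n)$, and hence of $\Omega(F_n)$. In particular, no domain of discontinuity contains a boundary point of $\PS(F_n)$.
\item $\Omega(F_2)=\PS(F_2)$.
\end{enumerate}
\end{theorem}

So Minsky's domain cannot be continued across any point of its boundary, in any rank, and his conjecture holds in rank two. For $n\ge3$ we fall short of the full conjecture: we do not exclude further components of $\Omega(F_n)$, disjoint from the closure of $\PS(F_n)$. Section \ref{remarks} describes what such a component would have to look like.

Most of the work goes into the next theorem. We write $\ell_\rho(g)$ for the translation length of $\rho(g)$, and $\|g\|$ for the cyclically reduced word length of $g$.

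\begin{theorem}\label{criterion}
For $n\ge2$ and $\rho:F_n\to\PSLtC$, the following are equivalent.
\begin{enumerate}
\item $\rho$ is primitive-stable.
\item There is $c>0$ such that $\ell_\rho(w)\ge c\|w\|$ for all primitive $w$.
\item $\rho$ is Schottky on every proper free factor, and for each $L$ only finitely many primitive conjugacy classes satisfy $\ell_\rho(w)\le L$.
\end{enumerate}
\end{theorem}

This was known for $n=2$. In that rank Bowditch \cite{Bow} and Tan--Wong--Zhang \cite{TWZ} obtained linear growth from the $BQ$-conditions, Lee--Xu \cite{LX} and Series \cite{Ser} proved that $BQ=\PS(F_2)$, and Schlich \cite{Sch} extended both results to Gromov-hyperbolic spaces. Those proofs rely on the Farey description of primitive elements. Ours uses carrier graphs of nearly minimal length, as in White \cite{Wh}, Souto \cite{Sou} and Biringer--Souto \cite{BS}; see also the Nielsen methods of Kapovich--Weidmann \cite{KW}. The new point is to minimize only among graphs that keep a given primitive axis uniformly quasi-geodesic, and to show that shortening such a graph costs nothing in the quasi-geodesic constant.

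In rank two we prove more than Theorem \ref{main}(3). The $\SLtC$ character variety of $F_2$ is partitioned into invariant surfaces $S_\kappa$, on which the commutator of the generators has trace $\kappa$. Each carries an invariant area measure $m$.

\begin{theorem}\label{slices}
Let $\kappa\in\C$.
\begin{enumerate}
\item If $E\subset S_\kappa$ is a measurable set containing no primitive-stable character, then for $m$-almost every $\rho\in E$ there are infinitely many $\phi\in\Out(F_2)$ with $\phi\rho\in E$.
\item An open subset of $S_\kappa$ that meets only finitely many of its translates consists of primitive-stable characters.
\end{enumerate}
\end{theorem}

Thus the Bowditch set is the largest domain of discontinuity in every level set, including the type-preserving one, $\kappa=-2$.

Theorem \ref{main}(2) should be compared with the maximality of quasi-Fuchsian space among connected domains of discontinuity for closed surface groups (Souto--Storm \cite{SS}, Canary--Storm \cite{CS}). There the boundary points are discrete representations, which need not be the case here. Our use of holomorphic trace functions that omit $[-2,2]$ goes back to Sullivan \cite{Sul}. In rank two, related arguments with invariant area appear in Goldman--McShane--Stantchev--Tan \cite{GMST} and Rebelo--Roeder \cite{RR}.

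\section{Background and notation}

Fix a basis $x_1,\dots,x_n$ of $F_n$, and let $\til\Gamma$ be its Cayley tree. An element is \emph{primitive} if it belongs to some basis. When $\rho$ is understood, we write $gp$ for $\rho(g)p$.

\subsubsection*{Primitive stability}
A representation of a finitely generated free group is \emph{Schottky} if its orbit maps to $\Hyp^3$ are quasi-isometric embeddings. For a cyclic group this says that the generator is loxodromic. A representation $\rho$ of $F_n$ is \emph{primitive-stable} if an equivariant map $\tau:\til\Gamma\to\Hyp^3$, geodesic on edges, sends the axes of all primitive elements to quasi-geodesics with uniform constants. We use the following results.

\begin{theorem}[{Minsky \cite[Lemma 3.2, Theorem 3.3, Lemma 5.1]{Min}}]\label{minsky}
$\PS(F_n)$ is a domain of discontinuity containing the Schottky characters. Every domain of discontinuity is contained in $\PS'(F_n)$.
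\end{theorem}

\subsubsection*{Characters}
Let $\til\cv(F_n)$ be the $\SLtC$ character variety. Then $\cv(F_n)$ is its quotient by the finite group of sign changes, so the projection $\til\cv(F_n)\to\cv(F_n)$ is equivariant, open, proper and onto. We call a point of $\til\cv(F_n)$ primitive-stable if its image is. The irreducible characters form a complex manifold, open in $\til\cv(F_n)$. The traces of the elements $x_i$, $x_ix_j$ and $x_ix_jx_k$, for $i<j<k$, embed $\til\cv(F_n)$ in an affine space. All of these elements are primitive.

If $\rho$ is reducible, that is, fixes a point of $\partial\Hyp^3$, then $\ell_\rho=|h|$ for a homomorphism $h:F_n\to\R$. Every primitive vector of $\Z^n$ is the image of a primitive element, and infinitely many primitive vectors satisfy $|h|\le1$. Hence a reducible $\rho$ does not satisfy condition (3) of Theorem \ref{criterion}. Moreover, its character is that of a diagonal representation, which can be perturbed so that $h$ vanishes on a primitive vector. So the interior of $\PS'(F_n)$ contains no reducible character.

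\subsubsection*{Straight paths}
Call a path in $\Hyp^3$ \emph{$K$-straight} if each compact subpath has length at most $Kd+K$, where $d$ is the distance between its endpoints. Call it \emph{straight} if this holds for some $K$. We need the stability of quasi-geodesics and the local-to-global principle \cite[Chapter 3]{CDP}: for each $K\ge1$ there are $H(K)$, $R(K)$ and $K'$ such that the following hold.
\begin{itemize}
\item[(S1)] A compact $K$-straight path is within Hausdorff distance $H(K)$ of the geodesic segment with the same endpoints. A $K$-straight path of infinite length in both directions lies within $H(K)$ of a geodesic line.
\item[(S2)] A path whose subpaths of length at most $R(K)$ are $K$-straight is $K'$-straight.
\end{itemize}

\begin{lemma}\label{paths}
For each $K\ge1$ there is $K^+\ge K$ such that the following paths are $K^+$-straight:
\begin{enumerate}
\item a path obtained from a $K$-straight path by replacing non-overlapping compact subpaths with geodesic segments;
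\item a concatenation of $K$-straight paths from $m_j$ to $m_{j+1}$, $j\in\Z$, where the points $m_j$ lie within $1$ of a geodesic line, and their projections $m_j'$ to that line are in monotone order and at least $2$ apart.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=H(K)$.

(1) Let $p$ precede $q$ on the new path, with $p$ and $q$ not on the same new segment. If $p$ is on a new segment, choose $p^*$ within $H$ of $p$ on the subpath that was replaced. Otherwise put $p^*=p$. Choose $q^*$ in the same way. The new length from $p$ to $q$ exceeds the old length from $p^*$ to $q^*$ by at most $2H$. It is therefore at most $K(d(p,q)+2H)+K+2H$.

(2) Let $p$ be on the $i$th piece and $q$ on the $j$th, with $i<j$. Choose $p'\in[m_i',m_{i+1}']$ and $q'\in[m_j',m_{j+1}']$ within $H+1$ of $p$ and $q$. The length from $p$ to $m_{i+1}$ is at most $Kd(p',m'_{i+1})+K(H+3)$, and similarly for the length from $m_j$ to $q$. The $l$th piece has length at most $Kd(m_l',m_{l+1}')+3K\le3Kd(m_l',m_{l+1}')$. Summing, the length from $p$ to $q$ is at most $3Kd(p',q')+2K(H+3)$. Finally, $d(p',q')\le d(p,q)+2H+2$.
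\end{proof}

\section{Carrier graphs and primitive stability}

This section proves Theorem \ref{criterion}. The implication $(1)\Rightarrow(2)$ is immediate from the definition.

Assume (2). The finiteness assertion in (3) is clear. Let $A$ be a proper free factor, extend a basis of $A$ to a basis of $F_n$, and let $b$ be one of the added elements. For $g\in A$ the element $gb$ is primitive, and in this basis it is cyclically reduced of length $|g|+1$. Cyclic lengths in two bases are comparable. So for a fixed $o\in\Hyp^3$,
$$
d(o,go)\ge\ell_\rho(gb)-d(o,bo)\ge c'|g|-d(o,bo),
$$
with $c'>0$ independent of $g$. Thus $\rho|_A$ is Schottky, and (3) holds.

\emph{For the rest of the section we fix $\rho$ satisfying} (3). All constants may depend on $\rho$. Primitive elements are loxodromic, so there is $\epsilon>0$ with $\ell_\rho(w)\ge\epsilon$ for every primitive $w$.

\begin{lemma}\label{finite}
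Fix $L$. Up to simultaneous conjugation, there are only finitely many tuples $(b_1,\dots,b_m)$ that extend to a basis of $F_n$ and satisfy $\max_i d(p,b_ip)\le L$ for some $p\in\Hyp^3$.
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 3.4]{Min}. The elements $b_i$ and $b_ib_j$ ($i\ne j$) are primitive and have translation length at most $2L$. By (3), their cyclic lengths are bounded by some integer $N=N(L)$. If the axes of $b_i$ and $b_j$ in $\til\Gamma$ are at distance $D>0$, then $\|b_ib_j\|\ge2D$. So the $N$-neighborhoods of the axes meet pairwise, and since they are subtrees they have a common vertex. After conjugating this vertex to the identity, each $b_i$ has word length at most $3N$.
\end{proof}

\subsection*{Carriers}

\begin{definition}
Let $B$ be a free factor of $F_n$, possibly $F_n$ itself. A \emph{carrier} for $B$ is a simplicial tree $T$ with a free cocompact action of $B$, together with a $B$-equivariant map $f:T\to\Hyp^3$ sending each edge to a geodesic segment, possibly of length zero.
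\end{definition}

We measure lengths in $T$ and in $T/B$ through $f$, and write $|f|$ for the total length of $T/B$. The carrier is \emph{$K$-straight} if $f$ maps every segment of $T$ to a $K$-straight path.

An embedded loop in $T/B$ represents a primitive element of $F_n$, so it has length at least $\epsilon$. If $T/B$ has $v$ vertices, then any $v$ consecutive edges of a segment of $T$ project to a path containing an embedded loop. Hence
\begin{equation}\label{edges}
\text{a segment with $N$ edges has length at least }\epsilon\lfloor N/v\rfloor.
\end{equation}

A carrier may have a list of distinguished vertices $t_1,\dots,t_r$, called \emph{pins}. Its \emph{competitors} are the carriers $f'$ for $B$ with pins $t_1',\dots,t_r'$ such that $f'(t_i')=f(t_i)$. It is \emph{almost minimal} if $|f|\le|f'|+1$ for every competitor $f'$.

A carrier is \emph{reduced} if every vertex of $T/B$ of valence at most two is the image of a pin. Suppose $r\ge1$ or $B=F_n$. Then any carrier has a reduced competitor of no greater length: prune the unpinned vertices of valence one, erase those of valence two, and make the resulting edges geodesic. For reduced carriers with $r\le2$, only finitely many graphs $T/B$ occur.

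\begin{lemma}\label{uniform}
There is $K_0\ge1$ such that every reduced, almost minimal carrier for a proper free factor, with one or two pins, is $K_0$-straight.
\end{lemma}

\begin{proof}
Suppose that $f_k:T_k\to\Hyp^3$ is such a carrier for $B_k$ and is not $k$-straight. We pass to subsequences freely. We may assume that $T_k/B_k$ is a fixed graph, and that the length of each edge either stays bounded or tends to infinity. Call the edges of the second kind \emph{long}. Let $Z$ be a component of the subgraph formed by all the vertices and the bounded edges.

\smallskip
\emph{Step 1: a limit near $Z$.}
Fix a vertex $z\in Z$ and a basis of $\pi_1(Z,z)$. A lift $z_k\in T_k$ of $z$ identifies this basis with a tuple in $F_n$. The tuple extends to a basis of $F_n$, has fewer than $n$ entries, and moves $f_k(z_k)$ a bounded distance. By Lemma \ref{finite}, after conjugating $B_k$ and translating $f_k$ accordingly, we may assume that the tuple is independent of $k$. It generates a proper free factor $A$, so $\rho(A)$ is trivial or Schottky. Let $\Lambda$ be the limit set of $\rho(A)$.

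If $A$ has rank at least two, then $\rho(A)$ fixes no point at infinity, and so the points $f_k(z_k)$ stay bounded. If $A$ is trivial or cyclic, we make them bounded by composing $f_k$ with isometries that commute with $\rho(A)$.

Identify the component of the preimage of $Z$ through $z_k$ with the universal cover $\til Z$. Form an $A$-tree $Y$ by attaching to $\til Z$ one open ray for each end of a long edge incident to it. A compact subset of $Y$ can be regarded as a subset of $T_k$ for large $k$, by parametrizing the long edges by arclength. In this sense the maps $f_k$ converge, uniformly on compact sets, to an $A$-equivariant map $f_\infty:Y\to\Hyp^3$ that takes rays to geodesic rays. Let $r_1,\dots,r_s$ represent the $A$-orbits of rays, and let $\xi_i\in\partial\Hyp^3$ be the endpoint of $f_\infty(r_i)$.

\smallskip
\emph{Step 2: $\xi_i\notin\Lambda$, and $\xi_i\ne a\xi_j$ for $a\in A$ unless $i=j$ and $a=1$.}
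Fixed points of nontrivial elements of $A$ lie in $\Lambda$. So it suffices to exclude $\xi_i\in\Lambda$, and $\xi_i=a\xi_j$ with $j\ne i$. In the first case, convex cocompactness implies that $f_\infty(r_i)$ stays within some distance $C$ of $f_\infty(\til Z)$. In the second case, it stays within some distance $C$ of $f_\infty(ar_j)$.

Let $u\in r_i$ be at distance $C+3$ from the origin of $r_i$. Choose $v$ in $\til Z$, or in $ar_j$, with $d(f_\infty(u),f_\infty(v))\le C$. For large $k$ we have $d(f_k(u),f_k(v))<C+1$. Equivariantly subdivide $T_k$ at $u$ and $v$, delete the open segment between the origin of $r_i$ and $u$, and add a geodesic edge from $u$ to $v$. The path from the origin of $r_i$ to $v$ avoids the orbit of the deleted segment. So this operation slides the end of an edge along the rest of the graph, and its result is again a tree with a free $B_k$-action. It is a competitor of length less than $|f_k|-2$, contradicting almost minimality.

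\smallskip
\emph{Step 3: $f_\infty$ is uniformly straight on the segments of $Y$.}
This holds for segments of $\til Z$, because $\rho(A)$ is trivial or Schottky. The set $f_\infty(\til Z)$ accumulates at infinity only on $\Lambda$. The closure of each $f_\infty(r_j)$ is a compact subset of $\Hyp^3\cup(\partial\Hyp^3\setminus\Lambda)$, on which $A$ acts properly discontinuously. By Step 2, it follows that $\xi_i$ is not in the closure of $f_\infty(Y\setminus r_i)$.

Gromov products between points of $f_\infty(r_i)$ and points of $f_\infty(Y\setminus r_i)$ are therefore bounded. By equivariance there is $C'$ such that, for every ray $r$ with origin $o$, every $u\in r$ and every $v\notin r$,
$$
d(f_\infty(u),f_\infty(v))\ge d(f_\infty(u),f_\infty(o))+d(f_\infty(o),f_\infty(v))-C'.
$$
A segment of $Y$ not contained in a ray is a segment of $\til Z$, possibly extended into a ray at one or both ends. Applying the inequality at each such end shows that all segments are $K$-straight, for a single $K$.

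\smallskip
\emph{Step 4: conclusion.}
Take one $K$ that works for all the components $Z$, and let $R=R(K+1)$. By \eqref{edges}, the segments of $T_k$ of length at most $R$ that meet $\til Z$ have boundedly many edges. Up to the action of $A$, they lie in a fixed compact subset of $Y$ when $k$ is large. By convergence, they are then $(K+1)$-straight. Every segment of $T_k$ either meets a lift of some $Z$ or lies in a single edge. So (S2) shows that the $f_k$ are uniformly straight for large $k$, a contradiction.
\end{proof}

\subsection*{Keeping a primitive axis straight}

With $K_0$ from Lemma \ref{uniform} and the notation of Lemma \ref{paths}, set
$$
K=(K_0^+)^+,\qquad H=H(K).
$$
Then choose $R\ge R(K_0)$ so large that $(2R-K)/K>H+4$, and so that the following holds: if a geodesic segment of length at least $2R$ has its endpoints within $H$ of a geodesic line, then its midpoint is within $1$ of that line.

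For a primitive element $w$, let $\CC_w$ be the set of reduced carriers for $F_n$, without pins, that map the axis of $w$ to a $K$-straight path. This set is nonempty: take a rose whose petals form a basis containing $w$, and map the base vertex of its universal cover to the axis of $\rho(w)$. Choose $f_w\in\CC_w$ with
\begin{equation}\label{choice}
|f_w|\le|f'|+1\quad\text{for all }f'\in\CC_w.
\end{equation}

\begin{lemma}\label{short}
If some $f_w$ has an edge of length greater than $2R$, then $\rho$ is Schottky.
\end{lemma}

\begin{proof}
Write $f=f_w:T\to\Hyp^3$, and let $e$ be such an edge of $T/F_n$. Insert an edge $e_0$ of length zero at the midpoint of $e$. Deleting the interior of $e_0$ leaves one or two connected graphs. Their fundamental groups are nontrivial proper free factors, since all the original vertices have valence at least three. A lift of each is a reduced carrier, pinned at lifts of the endpoints of $e_0$. We call these carriers the \emph{pieces}.

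We claim that the pieces are almost minimal. Suppose not. Replace each piece that is not almost minimal by a reduced, almost minimal competitor that is shorter by more than $1$. Glue the translates of the pieces along the lifts of $e_0$, using the corresponding pins. The result is a carrier $f'$ for $F_n$ with $|f'|<|f|-1$. Collapsing the translates of the pieces gives the same Bass--Serre tree as before. By Lemma \ref{uniform}, all pieces of $f'$ are $K_0$-straight.

We check that $f'$ maps the axis of $w$ to a $K_0^+$-straight path. If this axis crosses no lift of $e_0$, it lies in a translate of a piece and there is nothing to prove. Otherwise the old and new axes cross the same sequence of lifts of $e_0$. Let $m_j$, $j\in\Z$, be the images of these lifts, which are the same for $f$ and $f'$.

The image $\gamma$ of the old axis is $K$-straight, so it lies within $H$ of a geodesic line. Each $m_j$ is the midpoint of a geodesic subpath of $\gamma$ of length more than $2R$. Hence $m_j$ is within $1$ of the line; let $m_j'$ be its projection. The length of $\gamma$ from $m_j$ to $m_{j+1}$ is at least $2R$, and so
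$$
d(m_j',m_{j+1}')\ge(2R-K)/K-2>H+2.
$$
By (S1), $m_j$ is within $H$ of $[m_{j-1},m_{j+1}]$, so $m_j'$ is within $H+2$ of $[m_{j-1}',m_{j+1}']$. It is farther than $H+2$ from both endpoints of this interval, and so it lies in the interval. Thus the $m_j'$ are in monotone order. The image of the new axis joins consecutive points $m_j$ by $K_0$-straight paths, and Lemma \ref{paths}(2) shows that it is $K_0^+$-straight.

The tree of $f'$ has no vertex of valence one. Erase its vertices of valence two and make the resulting edges geodesic. This does not increase the total length, and by Lemma \ref{paths}(1) the axis of $w$ is now $K$-straight. We have found an element of $\CC_w$ of length less than $|f|-1$, contrary to \eqref{choice}. The claim follows.

By Lemma \ref{uniform}, the pieces of $f$ are $K_0$-straight. A segment of $T$ of length at most $R$ lies either in a translate of a piece or in a lift of $e$. So $f$ is straight by (S2). Together with \eqref{edges}, this shows that $f$ is a quasi-isometric embedding of $T$ with its combinatorial metric. Hence $\rho$ is Schottky.
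\end{proof}

\begin{proof}[Proof of $(3)\Rightarrow(1)$ in Theorem \ref{criterion}]
Schottky representations are primitive-stable. So by Lemma \ref{short} we may assume that, for every primitive $w$, all edges of $f_w:T_w\to\Hyp^3$ have length at most $2R$. There are at most $3n-3$ edges in $T_w/F_n$.

A maximal subtree of $T_w/F_n$ and a vertex $v_w\in T_w$ determine a basis of $F_n$. This basis moves $f_w(v_w)$ a distance bounded independently of $w$. By Lemma \ref{finite}, we can choose $v_w$ within its orbit so that the basis belongs to a fixed finite list. Therefore only finitely many based $F_n$-trees $(T_w,v_w)$ occur. Since $\rho$ is irreducible, the points $f_w(v_w)$ lie in a compact set.

For each of these trees $T$, fix an equivariant quasi-isometry $\psi_T:T\to\til\Gamma$. Then $f_w$ is at uniformly bounded distance from $\tau\circ\psi_{T_w}$. By \eqref{edges} and the bound on edge lengths, $f_w$ maps the axis of $w$, parametrized combinatorially, to a uniform quasi-geodesic. The image of this axis under $\psi_{T_w}$ is at uniformly bounded Hausdorff distance from the axis of $w$ in $\til\Gamma$. Hence $\tau$ maps the latter axis to a uniform quasi-geodesic, and $\rho$ is primitive-stable.
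\end{proof}

\section{The largest domain of discontinuity}

Condition (2) of Theorem \ref{criterion} involves only translation lengths, and these can be controlled by the Schwarz lemma.

Let $\mathcal L\subset\til\cv(F_n)$ be the set of characters for which every primitive element is loxodromic, that is, has trace in $V=\C\setminus[-2,2]$. Let $d_V$ be the hyperbolic distance on $V$. For $\rho,\sigma\in\mathcal L$ define
$$
\delta(\rho,\sigma)=\sup_{w\text{ primitive}}d_V\bigl(\tr\rho(w),\tr\sigma(w)\bigr)\in[0,\infty].
$$
This function is symmetric, is $\Out(F_n)$-invariant, and satisfies the triangle inequality.

\begin{lemma}\label{metric}
Let $\rho\in\mathcal L$.
\begin{enumerate}
\item Every neighborhood of $\rho$ in $\til\cv(F_n)$ contains a $\delta$-ball about $\rho$.
\item If $\delta(\rho,\sigma)<\infty$, then $\rho$ is primitive-stable if and only if $\sigma$ is.
\item If $z\mapsto\rho_z$ is a holomorphic map from the unit ball of $\C^N$ to $\til\cv(F_n)$ with image in $\mathcal L$, then $\delta(\rho_0,\rho_z)\le\log\frac{1+|z|}{1-|z|}$.
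\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because finitely many primitive traces embed $\til\cv(F_n)$.

For (2), the map $\lambda\mapsto2\cosh(\lambda/2)$ is a covering of $V$ by the right half-plane, and an element with trace $2\cosh(\lambda/2)$ has translation length $\operatorname{Re}\lambda$. The function $\log\operatorname{Re}\lambda$ is $1$-Lipschitz for the hyperbolic metric. Hence, for every primitive $w$,
\begin{equation}\label{harnack}
e^{-\delta(\rho,\sigma)}\ell_\rho(w)\le\ell_\sigma(w)\le e^{\delta(\rho,\sigma)}\ell_\rho(w).
\end{equation}
Now apply Theorem \ref{criterion}.

Part (3) is the Schwarz--Pick lemma, applied to each primitive trace on the complex disk through $0$ and $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts (1) and (2)]
Let $W\subset\til\cv(F_n)$ be the preimage of $\inte\PS'(F_n)$. It is open, is contained in $\mathcal L$, and consists of irreducible characters. So it is a complex manifold. Applying Lemma \ref{metric}(3) in a coordinate ball, we get
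\begin{equation}\label{continuous}
\delta(\rho_k,\rho)\to0\quad\text{whenever }\rho_k\to\rho\in W.
\end{equation}

By Theorem \ref{minsky},
$$
\PS(F_n)\subset\Omega(F_n)\subset\inte\PS'(F_n).
$$
By \eqref{continuous} and Lemma \ref{metric}(2), the points of $W$ that are not primitive-stable form an open set. Its image $\inte\PS'(F_n)\setminus\PS(F_n)$ is therefore open. So $\PS(F_n)$ is both open and closed in $\inte\PS'(F_n)$, which proves (2).

The set $\Omega(F_n)$ is open and invariant. Suppose that some compact subset of it meets infinitely many of its translates. The preimage of this subset in $W$ is compact. So there are distinct $\phi_k\in\Out(F_n)$ and points $\rho_k\to\rho$ with $\phi_k\rho_k\to\sigma$, where $\rho,\sigma\in W$ project to $\Omega(F_n)$. By invariance and \eqref{continuous},
$$
\delta(\phi_k\rho,\sigma)\le\delta(\rho,\rho_k)+\delta(\phi_k\rho_k,\sigma)\to0.
$$
Hence $\delta(\phi_j^{-1}\phi_k\rho,\rho)\to0$ as $j,k\to\infty$. By Lemma \ref{metric}(1), for every neighborhood of $\rho$ there are infinitely many elements of $\Out(F_n)$ that map $\rho$ into it. So the image of $\rho$ lies in no domain of discontinuity. This contradiction proves (1).
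\end{proof}

\section{Rank 2}

Write $F_2=\langle a,b\rangle$. The traces $(x,y,z)$ of $a$, $b$ and $ab$ identify $\til\cv(F_2)$ with $\C^3$, and
$$
S_\kappa=\{x^2+y^2+z^2-xyz-2=\kappa\}.
$$
The action of $\Out(F_2)$ is generated by the maps sending $(x,y,z)$ to
$$
(y,x,z),\qquad(x,y,xy-z),\qquad(x,z,xz-y).
$$
The last of these, which we call $D$, corresponds to replacing the basis $(a,b)$ by $(a,ab)$.

These maps preserve $\kappa$ and have Jacobian $\pm1$. So they preserve, up to sign, the residue form
$$
\omega=\frac{dx\wedge dy}{2z-xy},
$$
which is holomorphic and nowhere zero on the smooth part of $S_\kappa$. The measure $m$ is $|\omega\wedge\bar\omega|$. A singular point of $S_\kappa$ has $x=y=z=0$ or $x^2=y^2=z^2=4$, so there are finitely many, and none lies in $\mathcal L$.

The idea is that each primitive class of bounded length forces a visit of the orbit to a fixed set of finite area.

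\begin{lemma}\label{count}
Let $E\subset S_\kappa$ be measurable. Suppose there is $M$ such that $\#\{\phi\in\Out(F_2):\phi\sigma\in E\}\le M$ for every $\sigma\in S_\kappa$. Then almost every point of $E$ is primitive-stable.
\end{lemma}

\begin{proof}
Let $S^*\subset S_\kappa$ be the set where $x\notin[-2,2]$ and $x^2\ne\kappa+2$. Its complement is null, because $x$ is nowhere locally constant. On $S^*$ write $x=\mu+\mu^{-1}$ with $|\mu|>1$, and put
$$
P=z-\mu^{-1}y,\qquad Q=z-\mu y.
$$
Then
$$
PQ=\kappa+2-x^2\ne0,\qquad P+Q=2z-xy,\qquad y=\frac{P-Q}{\mu-\mu^{-1}}.
$$
So $(x,P)$ are coordinates on $S^*$, in which
$$
D(x,P)=(x,\mu P),\qquad\omega=\frac{dx\wedge dP}{(\mu-\mu^{-1})P}.
$$
For $L>0$ let $Z_L\subset S^*$ be the set where $|x|\le L$ and $1\le|P|<|\mu|$. Since $(\mu-\mu^{-1})^2=x^2-4$, its measure is a constant multiple of
$$
\int_{|x|\le L}\frac{\log|\mu|}{|x^2-4|}\,d\mathrm{Area}(x),
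$$
which is finite.

Let $N_L(\rho)=\#\{\phi:\phi\rho\in Z_L\}$. By invariance of $m$,
$$
\int_E N_L\,dm=\sum_\phi m(\phi E\cap Z_L)\le M\,m(Z_L)<\infty.
$$
Thus for almost every $\rho\in E$, the number $N_L(\rho)$ is finite for all $L$, and the whole orbit of $\rho$ lies in $S^*$. For such a $\rho$ all primitive elements are loxodromic, so $\rho$ is Schottky on every proper free factor.

Let $a'$ be primitive with $|\tr\rho(a')|\le L$, and complete it to a basis $(a',b')$. For some $j\in\Z$, the trace coordinates of $\rho$ in the basis $(a',a'^jb')$ lie in $Z_L$. Distinct conjugacy classes $[a']$ give distinct outer automorphisms, so there are at most $N_L(\rho)$ such classes. A bound on translation length gives a bound on trace. Hence $\rho$ satisfies condition (3) of Theorem \ref{criterion}, and is primitive-stable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slices}]
(1) Let $E_M$ be the set of $\rho\in E$ for which at most $M$ elements $\phi$ satisfy $\phi\rho\in E$. Then $E_M$ satisfies the hypothesis of Lemma \ref{count} and contains no primitive-stable point. So it is null, for every $M$.

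(2) Let $U\subset S_\kappa$ be open, and suppose that $\phi U\cap U\ne\emptyset$ for only $M<\infty$ elements $\phi$.

We first show that $U\subset\mathcal L$. Otherwise, after a change of basis, $U$ contains a point $(x,y,z)$ with $x\in[-2,2]$. The equation of $S_\kappa$ is monic in $z$, so we can perturb $x$ and $z$ to find a point of $U$ with $x=2\cos\theta$, $0<\theta<\pi$. For this value of $x$, the map $D$ acts linearly on $(y,z)$ with distinct eigenvalues $e^{\pm i\theta}$. Infinitely many powers of $D$ then return the point to $U$. This is impossible, since $D$ has infinite order.

In particular $U$ is smooth, and every point of $U$ is the center of a coordinate ball $U'\subset U$. This ball has positive measure and satisfies the hypothesis of Lemma \ref{count}, so it contains a primitive-stable point. By Lemma \ref{metric}(2) and (3), its center is primitive-stable too.
\end{proof}

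\begin{proof}[Proof of Theorem \ref{main}, part (3)]
A point of $\Omega(F_2)$ has an open neighborhood that meets only finitely many of its translates. The same is true of the preimage of this neighborhood in $\C^3$, and of the intersection of that preimage with each $S_\kappa$. By Theorem \ref{slices}(2), the point is primitive-stable. The reverse inclusion is part of Theorem \ref{minsky}.
\end{proof}

\section{Further remarks and questions}\label{remarks}

\subsection*{The boundary of $\PS(F_n)$}
Theorem \ref{main}(2) says that every boundary point of $\PS(F_n)$ is a limit of characters outside $\PS'(F_n)$. For $n\ge3$, those are in turn limits of \emph{redundant} characters, the ones for which some proper free factor has dense image \cite[Lemma 5.1]{Min}. The action on the redundant set is minimal and ergodic \cite{GM}. So for $n\ge3$ this ergodic region accumulates at every point of the boundary of $\PS(F_n)$.

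The theorem also decides which Kleinian free groups can lie in a domain of discontinuity.

\begin{corollary}
A discrete faithful character of $F_n$ lies in a domain of discontinuity if and only if it is primitive-stable.
\end{corollary}

\begin{proof}
By the Density Theorem \cite{NS,Oh}, every discrete faithful character of $F_n$ is a limit of Schottky characters. It therefore lies in the closure of $\PS(F_n)$, and Theorem \ref{main}(2) applies.
\end{proof}

Jeon, Kim, Ohshika and Lecuire \cite{JKOL} describe the primitive-stable discrete faithful characters in terms of their cusps and ending laminations.

\subsection*{What remains for $n\ge3$}
Suppose that $\Omega(F_n)$ has a component not contained in $\PS(F_n)$. By Theorem \ref{main}(2) it misses the closure of $\PS(F_n)$. By Theorem \ref{criterion} and \eqref{harnack}, there is an infinite sequence of primitive conjugacy classes whose translation lengths are uniformly bounded on each compact subset of the component. Minsky's conjecture is thus equivalent to the assertion that, on a domain of discontinuity, only finitely many primitive classes have length below any given bound.

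In rank two this assertion came from the finiteness of $m(Z_L)$, which depends on the invariance of the commutator trace. We have no substitute for that estimate in higher rank. Minsky's stronger question, whether $\PS(F_n)=\inte\PS'(F_n)$, is not settled here even for $n=2$. In that rank, Theorem \ref{main} shows that any further component of $\inte\PS'(F_2)$ would be disjoint from every domain of discontinuity.

\end{document}
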